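\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Accessibility and Random Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Accessibility of finitely generated groups is shown to be invariant under $L^p$ measure equivalence if and only if $p\geq 1$. The proof rests on a characterization of accessible unimodular graphs by random systems of cuts. A finitely presented group with an inaccessible commensurated subgroup is also described.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an infinite, connected, locally finite graph. A {\it cut} is a set $A$ of vertices that is joined to its complement by only finitely many edges. The number of these edges is its {\it size} $s(A)$. A ray eventually stays on one side of each cut, and two rays define the same {\it end} if no cut separates them. Following Thomassen and Woess \cite{TW}, we call $X$ {\it accessible} if there is a number $k$ such that any two ends can be separated by deleting at most $k$ vertices.

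By Stallings' theorem \cite{St}, a finitely generated group with more than one end splits over a finite subgroup. The group is {\it accessible} if it is the fundamental group of a finite graph of groups with finite edge groups and with vertex groups that are finite or one-ended. Dunwoody proved that finitely presented groups are accessible \cite{D1}, and that some finitely generated groups are not \cite{D2}. Linnell \cite{Li} proved accessibility when the finite subgroups have bounded order. In \cite{TW} it is shown that a group is accessible exactly when its Cayley graph is, so that accessibility is a quasi-isometry invariant. Dunwoody \cite{D3} used the behaviour of ends under quasi-isometry to distinguish an inaccessible vertex transitive graph from all Cayley graphs.

In this paper we ask how much further the property of being accessible can be transported. Finitely generated groups $G,H$ are {\it measure equivalent} if they have commuting, measure preserving actions on a non-zero $\sigma$-finite measure space $\Omega$, with fundamental domains $D_G,D_H$ of finite measure. Define $\alpha:\Omega\to G$ and $\beta:\Omega\to H$ by $\omega\in\alpha(\omega)D_G$ and $\omega\in\beta(\omega)D_H$. The groups are {\it $L^p$ measure equivalent} if all this can be arranged with
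\[
\int_{D_G}|\alpha(h\omega)|^p\,d\omega<\infty,\qquad \int_{D_H}|\beta(g\omega)|^p\,d\omega<\infty
\]
for every $h\in H$ and $g\in G$, where $|\cdot|$ is word length. The case $p=1$ is the integrable measure equivalence of Bader, Furman and Sauer \cite{BFS}.

\begin{theorem}\label{main}
Let $p\geq1$. A finitely generated group that is $L^p$ measure equivalent to an accessible group is accessible. On the other hand, there is an inaccessible group that is $L^p$ measure equivalent, for every $p<1$, to a one-ended group.
\end{theorem}

In particular a group that is integrably measure equivalent to a finitely presented group is accessible. The closest earlier work is that of Bowen \cite{Bo}. He showed that an integrable orbit equivalence extends to the end compactifications, and accessibility appears as a hypothesis in his results on free groups. A homeomorphism of ends does not decide accessibility. Unlike a quasi-isometry, an integrable equivalence can take cuts of bounded size to cuts of unbounded size. What it does preserve is the finiteness of a certain average, and we show that this is enough.

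A set $\cc$ of cuts will be called {\it spanning} if the indicator function of every cut is a linear combination of a constant, a finitely supported function, and indicator functions of members of $\cc$. Two cuts are {\it nested} if a side of one is disjoint from a side of the other. If the members of $\cc$ are pairwise nested, as in a tree decomposition, then spanning just means that $\cc$ separates any two ends. The {\it load} of an edge is the number of members of $\cc$ that separate its vertices.

\begin{theorem}\label{crit}
Let $G$ be a closed, unimodular, vertex transitive group of automorphisms of $X$. Then $X$ is accessible if and only if there is a random spanning set of cuts, with $G$-invariant law, for which every edge has finite expected load.
\end{theorem}

Here no bound is placed on the sizes of the cuts. The proof measures, by a von Neumann dimension $\rho(k)$, what is missed by the cuts of size at most $k$. Finite expected load forces $k\rho(k)\to0$, whereas in an inaccessible graph $\limsup k\rho(k)\geq 1/6$. The use of such a dimension to control splittings goes back to Linnell \cite{Li}, and it was taken up for unimodular groups in \cite{CMW}. The new point is to compare it with the size of a cut.

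The graph of \cite{D3} is built from a commensurated subgroup, and it is self-similar. Our last result shows that these two ingredients can be combined inside a finitely presented group. Recall that $N\leq G$ is {\it commensurated} if $N\cap gNg^{-1}$ has finite index in $N$ for every $g\in G$.

\begin{theorem}\label{comm}
There is a finitely presented group that acts on a locally finite tree, with one orbit of vertices, in such a way that the vertex stabilizers are finitely generated and inaccessible. Thus a finitely generated commensurated subgroup of a finitely presented group need not be accessible.
\end{theorem}

Two natural questions are not settled here. We do not know whether Theorem \ref{crit} holds without unimodularity, or whether a finitely generated {\it normal} subgroup of a finitely presented group can be inaccessible.

\section{The trees}

In this section and the next, $X$ and $G$ are as in Theorem \ref{crit}, and $d$ is the valency of $X$. We write $|K|$ for the Haar measure of an open subgroup $K$, normalized so that vertex stabilizers have measure $1$. If $K$ is not compact then $1/|K|=0$. When $X$ is a Cayley graph of $G$, this is just the order of $K$.

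Let $Q,Q'$ be $G$-sets with finitely many orbits and compact open stabilizers. Unimodularity gives the {\it mass transport principle} \cite{BLPS}: if $F:Q\times Q'\to[0,\infty]$ is $G$-invariant, then
\[
\sum_{q\in G\backslash Q}\frac1{|G_q|}\sum_{q'\in Q'}F(q,q')=\sum_{q'\in G\backslash Q'}\frac1{|G_{q'}|}\sum_{q\in Q}F(q,q').
\]
A closed invariant subspace of $\ell^2(Q)$ with orthogonal projection $P$ has dimension $\sum_{q\in G\backslash Q}\|P\one_q\|^2/|G_q|$. This is additive on orthogonal sums. By polar decomposition and mass transport, it is preserved by bounded equivariant injections with dense image.

Let $E$ be the set of directed edges of $X$, and let $E_o$ consist of those leaving a fixed vertex $o$. For $Q=E$ the dimension is $\sum_{e\in E_o}\|P\one_e\|^2$. Put $\nabla f(x,y)=f(y)-f(x)$. For a cut $A$ let $\delta A\subset E$ be the support of $\nabla\one_A$, so that $\delta A$ has $2s(A)$ elements. Let $W\subset\ell^2(E)$ be the closed span of all the $\nabla \one_A$, and let $W_k$ be the closed span of those with $s(A)\leq k$. We put
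\[
\rho(k)=\dim W-\dim W_k .
\]

The cuts form a Boolean algebra $\cb$. Let $\cb_k$ be the subalgebra generated by the cuts of size at most $k$. We use the following theorem of Dicks and Dunwoody \cite[II.2.20]{DD}. There is an increasing sequence of $G$-invariant sets $\ce_k$ of pairwise nested cuts, such that $\ce_k$ generates $\cb_k$, its members have size at most $k$, and each edge has finite load in $\ce_k$. We take $k\geq d$, add all one-point sets to $\ce_k$, and close it under complements. The properties just listed are unaffected.

For $A,B\in\ce_k$ the product $\one_A\one_B$ is one of $0$, $\one_A$, $\one_B$, $\one_A+\one_B-1$. Hence
\begin{equation}\label{span}
\text{$\one_A$ is a linear combination of the $\one_B$, $B\in\ce_k$, for every $A\in\cb_k$.}
\end{equation}

The set $\ce_k$ is the set of oriented edges of a $G$-tree, its structure tree \cite[II.1]{DD}. Let $T_k$ be the barycentric subdivision of this tree. Then $G$ acts on $T_k$ without inversions and with finitely many orbits. Because of the one-point sets, $VX$ is an orbit of leaves of $T_k$. Each edge $e$ of $T_k$ divides $VX$ into a member $A$ of $\ce_k$ and its complement, and $G_e$ is the stabilizer of $A$. This group permutes the at most $k$ vertices of $A$ that have a neighbour outside $A$. So it is compact and open, and
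\begin{equation}\label{order}
|G_e|\leq k.
\end{equation}
Collapsing the edges that come from $\ce_k\setminus\ce_{k-1}$ gives a map $T_k\to T_{k-1}$. Put
\[
\chi(T_k)=\sum_{v\in G\backslash VT_k}\frac1{|G_v|}-\sum_{e\in G\backslash ET_k}\frac1{|G_e|}.
\]

\begin{lemma}\label{euler}
$\dim W_k=1-\chi(T_k)$.
\end{lemma}

\begin{proof}
Orient $T=T_k$ invariantly. Each $\xi\in\ell^2(ET)$ is the gradient of a function $F$ on $VT$, unique up to a constant. Put $\Phi\xi=\nabla(F|_{VX})$. Adjacent vertices of $X$ are joined in $T$ by paths of bounded length, and an edge of $T$ lies on the paths of at most $2k$ directed edges of $X$. So $\Phi:\ell^2(ET)\to\ell^2(E)$ is bounded. It is equivariant, and by \eqref{span} the closure of its image is $W_k$.

If $\Phi\xi=0$, we may take $F=0$ on $VX$. Let $v\in VT$, and let $e_1,\dots,e_l$ be a path from $v$ to $VX$. Then $F(gv)^2\leq l\sum_i\xi(ge_i)^2$ for all $g\in G$. Integrating over $G$ gives
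\[
|G_v|\sum_{w\in Gv}F(w)^2\leq l\sum_i|G_{e_i}|\,\|\xi\|^2 .
\]
Thus $F\in\ell^2(U)$, where $U$ is the set of vertices outside $VX$ with compact stabilizer, and $F$ vanishes off $U$. Conversely the vertices of $U$ have bounded valency, so the gradient maps $\ell^2(U)$ boundedly and injectively into $\ker\Phi$. Therefore $\dim\ker\Phi=\sum_{v\in G\backslash VT}1/|G_v|-1$. We subtract this from $\dim \ell^2(ET)=\sum_{e\in G\backslash ET}1/|G_e|$.
\end{proof}

\begin{lemma}\label{gap}
If $X$ is inaccessible, then $\rho(m-1)\geq 1/(6m)$ for infinitely many $m$.
\end{lemma}

\begin{proof}
Let $m>d$. For a vertex $v$ of $T_{m-1}$ let $Y_v$ be the subtree of $T_m$ that collapses to it. The group $G_v$ acts on $Y_v$ with finitely many orbits. Let $\chi(Y_v)$ be the Euler characteristic of this action, defined as above. By Lemma \ref{euler},
\[
\dim W_m-\dim W_{m-1}=\sum_{v\in G\backslash VT_{m-1}}c_v,\qquad\text{where}\quad c_v=\frac1{|G_v|}-\chi(Y_v).
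\]
A leaf of $Y_v$ has the same stabilizer as its edge. So deleting an orbit of leaves, with their edges, does not change $\chi(Y_v)$, and the deleted vertices have compact stabilizers. After finitely many such steps we reach a tree $Y'_v$ that is a single vertex or has no leaves.

In the first case $c_v=0$. In the second case $G_v$ is not compact. Write $\nu(w)\in\{2,3,\dots,\infty\}$ for valency in $Y_v'$. Then $1/|G_w|$ is the sum of $1/(\nu(w)|G_e|)$ over the $G_w$-orbits of edges $e$ at $w$. Hence
\[
c_v=\sum_{e\in G_v\backslash EY'_v}\frac1{|G_e|}\Bigl(1-\frac1{\nu(\iota e)}-\frac1{\nu(\tau e)}\Bigr),
\]
where $\iota e,\tau e$ are the vertices of $e$. Each bracket is $0$ or at least $1/6$. Using \eqref{order}, we are left with three possibilities:
\begin{enumerate}
\item[(a)] $Y'_v$ is a vertex, and $c_v=0$;
\item[(b)] $Y'_v$ is a line, $c_v=0$, and all the vertices of $Y_v$ have compact stabilizers;
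\item[(c)] $c_v\geq1/(6m)$.
\end{enumerate}
If (c) occurs for infinitely many $m$, the lemma follows.

Suppose instead that (c) eventually stops occurring. From then on, the number of orbits of vertices of $T_m$ with non-compact stabilizer does not increase, and it drops each time (b) occurs. So there is an $m_1$ such that only (a) occurs for $m>m_1$.

Take such an $m$ and an edge $e$ of some $Y_v$. The tree $Y_v$ is bounded, and each of its vertices other than $Y'_v$ has finite valency in $T_m$. So the component of $Y_v\setminus e$ not containing $Y'_v$ is finite, and only finitely many edges of $T_{m-1}$ are attached to it. The corresponding side of $e$ is then a finite union of members of $\ce_{m-1}$. Thus $\cb_m=\cb_{m-1}$ for all $m>m_1$, and $\cb=\cb_{m_1}$. It follows that any two ends are separated by a cut of size at most $m_1$, so $X$ is accessible.
\end{proof}

\section{The cuts}

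We now prove Theorem \ref{crit}. Suppose first that any two ends can be separated by deleting $k_0\geq 1$ vertices, and put $k=dk_0$. The cuts of size at most $k$ then separate the points of the end compactification of $VX$. The cuts correspond to the clopen subsets of this compact space, so $\cb_k=\cb$. By \eqref{span}, the set $\ce_k$ is spanning. It is $G$-invariant and has bounded loads.

Conversely let $\cc$ be a random set of cuts as in the theorem. Let $n(e)$ be the load of $e$, and let $n_k(e)$ be its load in $\cc_k=\{A\in\cc\mid s(A)>k\}$. We will show that for $k\geq d$
\begin{equation}\label{tail}
2k\rho(k)\leq\sum_{e\in E_o}\E\,n_k(e).
\end{equation}
The right side tends to $0$ by dominated convergence. So $X$ is accessible by Lemma \ref{gap}.

Let $P$ be the projection onto the orthogonal complement of $W_k$ in $W$. For $A\in\cc_k$ put $w(A)=\bigl(\sum_{e\in\delta A}n(e)\bigr)^{-1}$. In the matrix $\bigl(w(A)\nabla\one_A(e)\bigr)_{A,e}$, every row and every column has $\ell^1$-norm at most $1$. By Schur's test we obtain, almost surely, a bounded operator
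\[
M:\ell^2(\cc_k)\to\ell^2(E),\qquad M\one_{\{A\}}=w(A)\,P\nabla\one_A .
\]
The projection $P$ kills the gradients of finitely supported functions and of cuts of size at most $k$. Since $\cc$ is spanning, the image of $M$ is dense in the image of $P$.

Let $U$ be the partial isometry in the polar decomposition of $M$. It depends measurably and equivariantly on $\cc$, and $UU^*=P$. Put $u(A,e)=\langle U\one_{\{A\}},\one_e\rangle^2$. Then
\[
\sum_{A}u(A,e)=\|P\one_e\|^2,\qquad\sum_e u(A,e)\leq1 .
\]
We apply the mass transport principle to
\[
F(e,e')=\E\sum_{A\in\cc_k,\ e'\in\delta A}\frac{u(A,e)}{2s(A)} .
\]
The mass sent out by $e$ is $\|P\one_e\|^2$, and the sum of this over $E_o$ is $\rho(k)$. The mass received by $e'$ is at most $\E\,n_k(e')/2k$. This gives \eqref{tail}, and Theorem \ref{crit} is proved.

\section{The coupling}

Next we prove the first statement of Theorem \ref{main}. The fundamental domains have finite measure, so it is enough to treat $p=1$. We may assume that the groups are infinite. Let $G$ be accessible, and let $\ce$ be the spanning set $\ce_k$ found above for its Cayley graph. There is a constant $K$ such that elements $g,g'$ are separated by at most $K|g^{-1}g'|$ members of $\ce$.

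For $\omega\in\Omega$ define $\phi_\omega:H\to G$ and $\psi_\omega:G\to H$ by
\[
\phi_\omega(h)=\alpha(h^{-1}\omega),\qquad\psi_\omega(g)=\beta(g^{-1}\omega).
\]
Then $\phi_{g\omega}(h)=g\phi_\omega(h)$ and $\phi_{h'\omega}(h'h)=\phi_\omega(h)$. The quotient $G\backslash\Omega$, which we identify with $D_G$, carries an $H$-invariant probability measure $\mu$. The first step is the counting argument that underlies Bowen's theorem on ends \cite{Bo}.

\begin{lemma}\label{pull}
For almost every $\omega$, preimages of cuts under $\phi_\omega$ and $\psi_\omega$ are cuts.
\end{lemma}

\begin{proof}
Fix a cut $A\subset G$ and a generator $t$ of $H$. Let $f(\omega)=1$ if $A$ separates $\alpha(\omega)$ from $\alpha(t^{-1}\omega)$, and let $f(\omega)=0$ otherwise. The number of $h$ for which $\phi_\omega^{-1}(A)$ separates $h$ from $ht$ is $\sum_hf(h^{-1}\omega)$. For $g'\in G$ there are at most $2s(A)|g'|$ elements $g$ such that $A$ separates $g$ from $gg'$. Hence
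\[
\int_{D_H}\sum_{h}f(h^{-1}\omega)\,d\omega=\int_\Omega f=\int_{D_G}\sum_gf(g\omega)\,d\omega\leq2s(A)\int_{D_G}|\alpha(t^{-1}\omega)|\,d\omega<\infty .
\]
So the sum is finite almost everywhere on $D_H$, and therefore on $\Omega$. There are only countably many pairs $(A,t)$. The argument for $\psi_\omega$ is the same.
\end{proof}

The distance from $h$ to $\psi_\omega\phi_\omega(h)$ need not be integrable, so the next step requires a different argument.

\begin{lemma}\label{back}
For almost every $\omega$, every cut $B\subset H$ differs from $B'=\phi_\omega^{-1}\psi_\omega^{-1}(B)$ by a finite set.
\end{lemma}

\begin{proof}
The function $r(\omega)=|\beta(\alpha(\omega)^{-1}\omega)|$ is $G$-invariant. As the actions commute, the distance from $h$ to $\psi_\omega\phi_\omega(h)$ is $r(h^{-1}\omega)$. Put $L_R=\{h\mid r(h^{-1}\omega)\leq R\}$. Every point of $L_R\cap(B\triangle B')$ is within distance $R$ of $\delta B$. So this set is finite for each $R$.

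Now fix an infinite set $\Delta\subset H$. Each of its elements lies in $L_R$ with probability $\mu(r\leq R)$. By Fatou's lemma, $\Delta\cap L_R$ is infinite with at least this probability, which tends to $1$ as $R\to\infty$. Thus almost surely each of the countably many infinite cuts of $H$ meets some $L_R$ in an infinite set. By Lemma \ref{pull} the set $B\triangle B'$ is a cut. It must therefore be finite.
\end{proof}

Put $\cc_\omega=\{\phi_\omega^{-1}(A)\mid A\in\ce\}$. We have $\cc_{g\omega}=\cc_\omega$ and $\cc_{h\omega}=h\cc_\omega$. So this is a random set of cuts of $H$, defined on $(G\backslash\Omega,\mu)$, with $H$-invariant law.

Let $B$ be a cut of $H$. By Lemma \ref{pull} and \eqref{span}, the indicator function of $\psi_\omega^{-1}(B)$ is a linear combination of indicator functions of members of $\ce$. Composing with $\phi_\omega$ and using Lemma \ref{back}, we see that $\cc_\omega$ is spanning. For $\omega\in D_G$ the load of the edge $(1,t)$ is at most $K|\alpha(t^{-1}\omega)|$, which is integrable. By Theorem \ref{crit}, $H$ is accessible.

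\section{The surfaces}

To complete the proof of Theorem \ref{main}, we make an arbitrary group one-ended by attaching surfaces. Gaboriau \cite{Ga} showed that the boundary of a surface behaves measurably like a free factor. We need a quantitative version of this. It is obtained by deleting the edges dual to a one-ended forest, a method used in \cite{CGMT}.

Let $K_0$ be a group with non-trivial generators $s_1,\dots,s_n$. Put $K=K_0*\Z^2$, and let $u$ be a basis element of $\Z^2$. Let $c_1,\dots,c_{4n}$ be a list in which each of the elements $s_iu$ and $s_iu^2$ appears twice. Each $c_j$ has infinite order, and $\langle c_j\rangle\cap\Z^2=1$. Put
\[
\Gamma=\langle K,\ a_j,\ b_j\mid [a_j,b_j]=c_j,\ 1\leq j\leq 4n\rangle,\qquad\Lambda=K*\langle t_1\rangle*\dots*\langle t_{4n}\rangle .
\]
Thus $\Gamma$ is a star of groups, with centre $K$ and with free groups $\Sigma_j=\langle a_j,b_j\rangle$ at the leaves. If $K_0$ is inaccessible then so is $\Lambda$, since it has $K_0$ as a free factor. We will show that $\Gamma$ is one-ended, and that $\Gamma$ and $\Lambda$ are $L^p$ measure equivalent for every $p<1$.

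Suppose that $\Gamma$ acts on a tree without inversions and with finite edge stabilizers. An element of infinite order then fixes at most one vertex. The group $\Z^2$ fixes a vertex $v$. If $c_j=c_{j'}$ with $j\neq j'$, then $\langle\Sigma_j,\Sigma_{j'}\rangle$ is a closed surface group, and so it also fixes a vertex. Hence $s_iu$, $u$ and their product all have fixed vertices. By \cite[I.6.5]{Se}, $s_iu$ and $u$ have a common fixed vertex, which must be $v$. So $K$ fixes $v$. Each surface group contains some $c_j$, and so it fixes $v$ too. Thus $\Gamma$ fixes $v$, and $\Gamma$ is one-ended by Stallings' theorem.

We drop the index $j$ for the moment. The one-holed torus has a cell structure with one vertex, two inner edges $a,b$, a boundary edge $c$, and one pentagon. Its universal cover has vertex set $\Sigma$. The pentagons, adjacent across inner edges, form a $4$-regular tree $D$.

We choose a random forest in $D$. Each vertex is given a {\it height} $h\geq0$. One of its edges leads {\it up} to its parent, two lead {\it down} if $h\geq1$, and the others are {\it idle}. At a starting vertex choose $h$ with probability $2^{-h-1}$, and arrange the edges uniformly at random. Now work outwards. Across an up edge the new vertex has height $h+1$ and sees the edge as down, and across a down edge the reverse holds. Across an idle edge the new vertex sees the edge as idle. Subject to these conditions, the new vertex is sampled from the same law as the starting vertex.

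A vertex has height $h$ with a given edge up, and has height $h+1$ with a given edge down, with the same probability $2^{-h-3}$. So the law does not depend on the starting vertex, and it is invariant under all automorphisms of $D$. A given edge is idle with probability $1/2$. A vertex of height $h$ has $2^{h+1}-1$ descendants, counting itself. This number has a finite $p$-th moment for every $p<1$.

Call an inner edge {\it kept} if its dual edge is idle. An inner edge $e$ that is not kept lies between a pentagon and its parent. Let $N(e)$ be the number of descendants of this pentagon, and put $N(e)=0$ if $e$ is kept.

\begin{lemma}\label{dual}
The $c$-edges and the kept edges form a spanning tree of $\Sigma$. The vertices of an inner edge $e$ are joined in it by a path of length at most $3N(e)+1$.
\end{lemma}

\begin{proof}
If $e$ is not kept, the $N(e)$ descendants form a polygon with $3N(e)+2$ sides. One side is $e$, and the others are $c$-edges or kept edges. This gives the path. Any cycle is the boundary, modulo $2$, of a non-empty finite set of pentagons. The parent of one of these lies outside the set, and so the cycle contains an edge that is not kept.
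\end{proof}

Let $Z$ be the probability space of the following independent choices:
\begin{itemize}
\item a forest as above for each coset $g\Sigma_j$ in $\Gamma$;
\item a uniformly random nested sequence of tilings by squares of side $2^l$, $l\geq0$, for each coset $g\Z^2$;
\item a uniform label in $[0,1]$ for each element of $\Gamma$.
\end{itemize}
The action of $\Gamma$ on $Z$ preserves the measure and is essentially free.

Fix $j$. Each $g\in\Gamma$ is the tail of $0$, $1$ or $2$ kept edges $(g,ga_j)$, $(g,gb_j)$, and the mean number is $1$. The points of a coset $g\Z^2$ lie in distinct cosets of $\Sigma_j$, so their numbers are independent. We match the tails in $g\Z^2$ with the points of $g\Z^2$ by the usual dyadic procedure (compare \cite{HPPS}). At stage $l$, within each square of side $2^l$, we match as many as possible of the unmatched tails and points, taking them in lexicographic order.

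The number of items then left over in a square is the absolute value of a sum of $4^l$ independent variables, each of mean $0$ and variance at most $1$. Its mean is at most $2^l$. So the probability that something at a given point is still unmatched is at most $2^{-l}$. In the limit we have, almost surely, a bijection. In the same way we match the heads of the kept edges with the points.

Let $R(g)$ be the greatest distance in $\Z^2$ by which the point $g$, or a tail or head at $g$, is moved in these two matchings. Then $R(g)>2^{l+1}$ has probability at most $2^{1-l}$, so $\E\,R(g)^q<\infty$ for $q<1$. For $g\in\Sigma_j$, the variable $R(g)$ depends on the forest $\mathcal F$ of the coset $\Sigma_j$ only through the numbers of tails and heads at $g$. These take finitely many values. So there is a constant $C_q$ with
\begin{equation}\label{cond}
\E\bigl(R(g)^q\mid\mathcal F\bigr)\leq C_q\qquad(g\in\Sigma_j,\ q<1).
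\end{equation}

We now let $\Lambda$ act on the set $\Gamma$ on the right. The group $K$ acts by multiplication. A point $g$ is matched to the tail of one kept edge with index $j$, and $g\cdot t_j$ is the point matched to the head of that edge.

Consider the graph whose vertices are the cosets of $K$ and whose edges are all the kept edges. It is obtained from the Bass--Serre tree of $\Gamma$ by replacing the star of each vertex $g\Sigma_j$ with a tree on its neighbours, namely the tree of Lemma \ref{dual} with the $c$-lines contracted. So it is a tree. Since the matchings stay within cosets of $K$, a reduced word of $\Lambda$ traces a reduced path in this tree. It follows that $\Lambda$ acts simply transitively on $\Gamma$.

The construction commutes with left multiplication by $\Gamma$. Hence $\lambda^{-1}z=(1\cdot\lambda)^{-1}z$, with the dot action determined by $z$, defines an essentially free action of $\Lambda$ on $Z$ with the same orbits as $\Gamma$. This orbit equivalence gives a measure equivalence with the same cocycles. It remains to estimate these on generators, and on $K$ there is nothing to prove. Let $p<q<1$.

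The $\Gamma$-length of $1\cdot t_j$ is at most $1$ plus the distances moved by the tail and the head of the edge matched to $1$. The first distance is at most $R(1)$. By mass transport, the $p$-th moment of the second is at most $2\E\,R(1)^p$. So the length has a finite $p$-th moment.

Finally let $e$ be the edge $(1,a_j)$ or $(1,b_j)$, and let $\ell$ be the length of the element of $\Lambda$ that takes one of its vertices to the other. Follow the path of Lemma \ref{dual}, which is determined by $\mathcal F$. A $c$-edge costs $|c_j|$, and a kept edge $(g,g')$ costs at most $R(g)+1+R(g')$. Since $x\mapsto x^q$ is subadditive, \eqref{cond} gives $\E(\ell^q\mid\mathcal F)\leq C(3N(e)+1)$ for a constant $C$. By Jensen's inequality,
\[
\E\,\ell^p\leq\E\bigl(C(3N(e)+1)\bigr)^{p/q}<\infty ,
\]
as $p/q<1$. This completes the proof of Theorem \ref{main}.

\section{The group}

We construct the group of Theorem \ref{comm}. The first step is an inaccessible group that contains a copy of itself with index two in a vertex group. It is a variation on the examples of \cite{D2,DJ}.

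Let $L=\Z/2\wr\Z$, with lamp $a$ and shift $s$. Its base group is $\mathbb F_2[s^{\pm1}]$. Multiplication by $1+s$ gives an injective endomorphism $\psi$ of $L$, with $\psi(s)=s$ and $\psi(a)=a\,sas^{-1}$. We have $L=\psi(L)\rtimes\langle a\rangle$. The elements $y_n=\psi^{n-1}(a)$, $n\geq 1$, are independent commuting involutions.

Let $J_n$ be generated by $L$ and by elements $x_m$, $m\geq n$, subject to
\[
x_m^2=1,\qquad x_{m+1}=x_my_mx_m,\qquad[x_m,y_i]=1\quad(i<m).
\]
The group $J=J_1$ is generated by $a$, $s$ and $x_1$.

There is a homomorphism $J_{n+1}\to L\times\Z/2$ that is the identity on $L$, takes $x_{n+1}$ to the generator of $\Z/2$, and takes $x_{m+1}$ to $y_m$ for $m>n$. So the subgroup $E_n=\langle y_1,\dots,y_n,x_{n+1}\rangle$ of $J_{n+1}$ is elementary abelian of order $2^{n+1}$. Put $A_n=E_n\rtimes\langle x_n\rangle$, where $x_n$ interchanges $y_n$ and $x_{n+1}$ and fixes the other generators. Comparing presentations shows that $J_n=A_n*_{E_n}J_{n+1}$. Also $E_n\leq A_{n+1}$, and so
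\[
J=A_1*_{E_1}A_2*_{E_2}\dots A_n*_{E_n}J_{n+1}.
\]
The group $A_n$ is larger than the edge groups next to it. It therefore fixes only one vertex of the Bass--Serre tree, and that vertex has finite stabilizer. So $A_n$ lies in no one-ended subgroup of $J$. In an accessible group the finite subgroups with this property have bounded order. Hence $J$ is inaccessible.

Adjoin the $x_m$, $m\geq2$, to $\psi(L)$, using only the relations that do not involve $y_1$. This gives a copy of $J$. The element $y_1$ acts on it by conjugating $\psi(L)$ and fixing each $x_m$, and the semidirect product has the presentation of $J_2$. Thus $\psi$ extends to an embedding of $J$, with
\[
\psi(x_m)=x_{m+1},\qquad J_2=\psi(J)\rtimes\langle y_1\rangle .
\]

Let $J^\circ$ be the kernel of the map $J\to\Z/2$ that is non-trivial on $x_1$ and kills $L$ and the other $x_m$. Let $J^*$ be the kernel of the retraction $J\to A_1$ that kills $s$ and the $x_m$, $m\geq3$. These subgroups have index $2$ and $8$, and $J^*\cap J_2=\psi(J^\circ)$. The group $J^*$ acts on the tree of $J=A_1*_{E_1}J_2$ with trivial edge stabilizers. So $\psi(J^\circ)$ is a free factor of $J^*$.

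Put $N=J*\langle z\rangle$, which is finitely generated and inaccessible. Let $N$ act on the ten points of $J/J^\circ\sqcup J/J^*$, with $z$ interchanging the two base points and fixing the rest. By Kurosh's theorem, the stabilizer $N_1$ of the first base point is the free product of $J^\circ$, $zJ^*z^{-1}$ and a free group. Hence
\[
N_1=J^\circ*z\psi(J^\circ)z^{-1}*M
\]
for some subgroup $M$. Let $\theta$ be the automorphism of $N_1$ that fixes $M$ and interchanges $g$ and $z\psi(g)z^{-1}$ for $g\in J^\circ$. We define
\[
G=\langle N,t\mid tgt^{-1}=\theta(g),\ g\in N_1\rangle .
\]
Its Bass--Serre tree has valency $20$, and the vertex stabilizers are the conjugates of $N$. In particular $N$ is commensurated.

It remains to show that $G$ is finitely presented. It is generated by $a,s,x_1,z,t$. We regard $y_m$ and $x_m$ as words in $a,s,x_1$, through their recursive definitions, and we put $w=z^{-1}t$. Take the relations $tgt^{-1}=\theta(g)$ for a finite set of generators of $N_1$, together with
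\begin{gather*}
a^2=x_1^2=[a,sas^{-1}]=[x_2,y_1]=1,\\
wsw^{-1}=s,\qquad waw^{-1}=a\,sas^{-1},\qquad wx_2w^{-1}=x_3 .
\end{gather*}
These hold in $G$, because $s,a,x_2\in J^\circ$. We have to deduce the relations of $J$ from them.

For $L$ we use Baumslag's argument \cite{Ba}. Put $a_i=s^ias^{-i}$, so that $wa_iw^{-1}=a_ia_{i+1}$. Suppose that $a_i$ and $a_j$ commute whenever $|i-j|\leq n$, where $n\geq1$. Conjugating $[a_0,a_n]=1$ by $w$ gives $[a_0a_1,a_na_{n+1}]=1$, and hence $[a_0,a_{n+1}]=1$. So all the relations of $L$ hold, and $wy_mw^{-1}=y_{m+1}$.

By induction $wx_mw^{-1}=x_{m+1}$ for $m\geq2$. Conjugating $[x_2,y_1]=1$ by powers of $w$ gives $[x_{m+1},y_m]=1$ for every $m$. The relations $x_m^2=1$, and $[x_{m+1},y_i]=1$ for $i<m$, follow by induction from $x_{m+1}=x_my_mx_m$.

Thus $G$ is finitely presented although its commensurated subgroup $N$ is inaccessible, and Theorem \ref{comm} is proved.

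\end{document}
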